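\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\bq}{\mathbf q}
\newcommand{\bp}{\mathbf p}
\newcommand{\cP}{\mathcal P}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cA}{\mathcal A}
\newcommand{\tn}[1]{\lVert #1\rVert_{2\to\infty}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\title{P\'olya's conjecture for Neumann eigenvalues\\ in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

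\begin{document}
\maketitle

\begin{abstract}
We prove that there is an absolute constant $d_0$ such that the strict Neumann P\'olya inequality holds at every index for every open set of finite measure in $\R^d$, $d\ge d_0$. No regularity, symmetry or topological condition is imposed. The counting function exceeds the Weyl term by a fixed multiple of a heat-kernel perimeter. This yields a correction depending only on the volume, whose order is sharp in both the index and the dimension. The proof singles out four directions in which the set varies slowly on average, and counts eigenvalues by an operator-valued Pr\"ufer phase. Small holes are controlled by a Morawetz estimate for the reflection operator. The threshold $d_0$ is not computed.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $\Omega\subset\R^d$, $d\ge2$, be a nonempty open set of finite measure. The Neumann Laplacian is defined by the form $\int_\Omega|\nabla u|^2$ on $H^1(\Omega)$. Denote its min--max values by
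\[
 0=\mu_0(\Omega)\le\mu_1(\Omega)\le\mu_2(\Omega)\le\cdots .
\]
They are the eigenvalues, with multiplicity, whenever the spectrum is discrete. Put
\[
 \mathcal M_\Omega(\Lambda)=\#\{j\ge0:\mu_j(\Omega)<\Lambda\},\qquad
 \mathcal W_\Omega(\Lambda)=\frac{\omega_d|\Omega|}{(2\pi)^d}\Lambda^{d/2},
\]
where $\omega_d$ is the volume of the unit ball. The Weyl term $\mathcal W_\Omega$ reaches the value $k$ at the energy
\[
 W_k(\Omega)=4\pi^2\Bigl(\frac{k}{\omega_d|\Omega|}\Bigr)^{2/d}.
\]
For regular domains, Weyl's law \cite{Weyl} says that $\mu_k/W_k\to1$. The Neumann part of P\'olya's conjecture \cite{Polya1954} asserts that
\[
 \mu_k(\Omega)\le W_k(\Omega)\qquad\text{for all }k\ge1 .
\]

P\'olya \cite{Polya1961} and Kellner \cite{Kellner} proved this for tiling domains. For general domains it is known at $k=1$ by the Szeg\H{o}--Weinberger inequality \cite{Szego,Weinberger}, and at $k=2$ by the theorem of Bucur and Henrot \cite{BH}. Kr\"oger \cite{Kroger} proved it in an averaged form. His result implies
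\[
 \mathcal M_\Omega(\Lambda)\ge\frac2{d+2}\,\mathcal W_\Omega(\Lambda),
\]
with a coefficient that tends to zero as the dimension grows. On convex domains, Filonov improved the planar coefficient \cite{Filonov}, and Frank and Larson reduced the amount of averaging needed \cite{FL}. Laptev \cite{Laptev} and He and Wang \cite{HW} obtained the exact inequality for classes of products.

Separation of variables has settled several non-tiling cases. Filonov, Levitin, Polterovich and Sher treated the disk \cite{FLPS}. Neumann balls in higher dimensions were treated by the same authors \cite{FLPSn} and by Li \cite{LiBall}. Dai and Sun \cite{DS} proved the inequality for all planar annuli, with a correction of order $\sqrt k$; their paper is the starting point of this one. Li extended it to spherical shells \cite{LiShell}. He, Jiang, Lin and Wang \cite{HJLW} showed that an enhanced form of the inequality survives the removal of a sufficiently small hole. Most recently, Tang and Wang proved both parts of the conjecture for simply connected planar Lipschitz domains \cite{TWD,TWN}.

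Each of these exact results restricts the shape, the topology or the index. To our knowledge, the Neumann conjecture has not been established for all domains in any dimension $d\ge2$. We establish it in all but finitely many dimensions. For $\tau>0$, let
\[
 \cP_\Omega(\tau)=\int_{\R^d\setminus\Omega}e^{\tau\Delta}\one_\Omega>0
\]
be the amount of heat that has left $\Omega$ at time $\tau$ under the free heat flow.

\begin{theorem}\label{thm:main}
There are absolute constants $d_0$ and $c_0>0$ with the following property. For every $d\ge d_0$, every nonempty open set $\Omega\subset\R^d$ of finite measure, and every $\Lambda>0$,
\begin{equation}\label{eq:main}
 \mathcal M_\Omega(\Lambda)\ge\frac{\omega_d}{(2\pi)^d}\Lambda^{d/2}
 \Bigl(|\Omega|+c_0\,\cP_\Omega(d/\Lambda)\Bigr).
\end{equation}
In particular,
\begin{equation}\label{eq:polya}
 \mu_k(\Omega)<4\pi^2\Bigl(\frac{k}{\omega_d|\Omega|}\Bigr)^{2/d},\qquad k\ge1 .
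\end{equation}
\end{theorem}

The threshold $d_0$ depends on neither $\Omega$ nor $k$. We have not computed it, and the proof would give a very large value. The argument does not reach low dimensions, and the Dirichlet problem is not considered here.

The surplus in \eqref{eq:main} can be bounded below using only the volume.

\begin{corollary}\label{cor:volume}
There is an absolute constant $c>0$ such that, under the same assumptions and with $\mathcal W=\mathcal W_\Omega(\Lambda)$,
\begin{align}
 \mathcal M_\Omega(\Lambda)&\ge\mathcal W\bigl(1+c\min\{1,\sqrt d\,\mathcal W^{-1/d}\}\bigr),\label{eq:cor1}\\
 \mathcal M_\Omega(\Lambda)&\ge\mathcal W+c\bigl(1+\mathcal W^{1-1/d}\bigr),\label{eq:cor2}\\
 \mu_k(\Omega)&\le W_k(\Omega)\bigl(1+c\min\{1,\sqrt d\,k^{-1/d}\}\bigr)^{-2/d},\qquad k\ge1.\label{eq:cor3}
\end{align}
\end{corollary}

By \eqref{eq:cor2}, every domain in these dimensions satisfies the enhanced Neumann P\'olya inequality of \cite{HJLW}. The exponent $1-1/d$ is the counterpart of the square root in \cite{DS}.

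The proof begins with an observation of Laptev \cite{Laptev}, developed for operator-valued potentials in \cite{LW}: free directions turn a counting function into an averaged one, to which Kr\"oger's argument applies. An arbitrary set has no free directions. In high dimension, however, it varies slowly on average along four randomly chosen ones. We show that the count is at least the one obtained by freezing these four variables, up to a small multiple of the perimeter term. The frozen count exceeds the Weyl term by a fixed multiple of the same quantity.

There are two main difficulties. First, the ratio of volume to perimeter is unbounded. We can therefore afford no error proportional to the volume, and no logarithm of this ratio. In particular, we cannot smooth the count in the energy. We use instead a matrix Pr\"ufer phase in one coordinate, as in classical oscillation theory \cite[Chapter~10]{Atkinson}. Its normalization reproduces the volume term exactly. Tang and Wang \cite{TWD,TWN} also obtain the Weyl term as a total phase, from a different unitary family that is specific to the plane.

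Second, a small hole does not vary slowly in any direction. Its effect on the phase can have either sign, and the direct bound for that effect is about $d$ times the Weyl term of the hole. The holes may be arbitrarily many and arbitrarily placed. Proposition~\ref{prop:weak} shows that their oscillating contributions nevertheless cancel. Its proof adapts the interaction Morawetz method \cite{CKSTT,PV} and the Whitney decomposition of bilinear restriction theory \cite{TVV} to a damped operator equation.

\begin{table}[htbp]
\centering\small
\begin{tabular}{lll}
Contribution & Method & Result\\\hline
Regions where $\Omega$ has low density & quadratic trace bound & Proposition~\ref{prop:thin}\\
Rough part of the coefficients & Morawetz estimate & Proposition~\ref{prop:weak}\\
Slowly varying part & Pr\"ufer phase & Proposition~\ref{prop:phase}\\
Surplus of the frozen problem & plane waves & Proposition~\ref{prop:surplus}
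\end{tabular}
\caption{The four estimates in the proof.}\label{tab:plan}
\end{table}

Section~\ref{sec:prelim} collects the tools. Section~\ref{sec:thin} splits off the low-density part of $\Omega$, and Section~\ref{sec:model} reduces the rest to a problem on $\R^4$. Sections~\ref{sec:weak} and~\ref{sec:phase} estimate its phase. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof} by combining the estimates in Table~\ref{tab:plan}. Section~\ref{sec:corr} proves the corollary and discusses its sharpness.

\section{Preliminaries}\label{sec:prelim}

\subsection{Normalization and notation}

After a dilation we may assume that $\Lambda=d$. Put
\[
 \chi=\one_\Omega,\qquad \rho=e^{\Delta/10}\chi,\qquad \cP=\cP_\Omega(1/10),\qquad
 w=\frac{\omega_d\,d^{d/2}}{(2\pi)^d},\qquad \Sigma=w\cP .
\]
The Weyl term is $w|\Omega|$, and all errors will be compared with $\Sigma$. The count $\mathcal M_\Omega(d)$ is the negative index of
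\[
 \mathfrak q[u]=\int\chi\bigl(|\nabla u|^2-d|u|^2\bigr),
\]
that is, the largest dimension of a subspace on which $\mathfrak q$ is negative definite. With the unitary Fourier transform,
\begin{equation}\label{eq:perimeter}
 \cP=\int\chi(1-\rho)=\tfrac12\|\chi-\rho\|_1=\int|\hat\chi(K)|^2\bigl(1-e^{-|K|^2/10}\bigr)\dd K .
\end{equation}
We also write $\mathcal E(f)=\int|\hat f(K)|^2\min\{1,|K|^2\}\dd K$.

The dimension is always large, and \emph{all estimates are uniform in $\Omega$}. We write $X\lesssim Y$ for $X\le d^{o(1)}Y$. The symbol $d^C$ denotes a fixed power of $d$, and $O(d^{-\infty})$ means smaller than every such power. Three parameters $\varepsilon,\delta\in(0,1)$ and $M\ge1$ will be fixed at the end, independently of $d$ and $\Omega$. Constants in Sections~\ref{sec:model}--\ref{sec:phase}, and all $o(\cdot)$ terms, may depend on them. Elsewhere this dependence is shown.

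For operators, $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_2$ are the operator, trace and Hilbert--Schmidt norms. For an operator-valued function $X$, put $\|X\|_{(r)}^r=\int\|X\|_r^r$, integrating over all its variables. Finally, $\{X,Y\}=XY+YX$.

\subsection{Concentration in the momentum ball}

\begin{lemma}\label{lem:ball}
Let $m\in\{d-4,d\}$. On $\R^m$ put $T(p)=d-|p|^2$ and $\dd\nu=(2\pi)^{-m}\dd p$. For $s,k\ge0$ and $K\in\R^m$,
\begin{gather}
 \nu\{T>s\}\le Cwe^{-9s/20},\qquad \int_{T>-s}|p\cdot K|^k\dd\nu\le C_{s,k}\,w|K|^k,\label{eq:tail}\\
 \int_{T(p),\,T(p+K)>-s}\bigl(1+|T(p)|+|T(p+K)|+|K|^2\bigr)^k\dd\nu\le C_{s,k}\,we^{-|K|^2/10},\label{eq:lens}\\
 \nu\{T(p)>-s,\ T(p+K)\le-s-M\}\le C_{s,k}\,w\min\Bigl\{1,\frac{|K|+|K|^2}M\Bigr\}^k.\label{eq:jump}
\end{gather}
If $m=d-4$, then
\begin{equation}\label{eq:gain}
 \int T_+^2\dd\nu=32\pi^2w,\qquad
 \int|T_+(p)-T_+(p+K)|^2\dd\nu\ge cw\min\{1,|K|^2\}.
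\end{equation}
\end{lemma}

\begin{proof}
For real $s$ we have $\nu\{T>s\}=\nu\{T>0\}(1-s/d)_+^{m/2}$, and $\nu\{T>0\}\le4\pi^2w$. One coordinate of a uniform point of the sphere of radius $\sqrt m$ has moments bounded independently of $m$. These facts give \eqref{eq:tail}. For \eqref{eq:lens}, apply the tail bound at the midpoint, using
\[
 T(p+K/2)=\tfrac12\bigl(T(p)+T(p+K)\bigr)+\tfrac14|K|^2 .
\]
The polynomial weight is absorbed because $9/80>1/10$. On the set in \eqref{eq:jump} one has $2p\cdot K+|K|^2\ge M$, so Chebyshev's inequality applies.

The identity in \eqref{eq:gain} follows by integrating out four variables in the ball of $\R^d$. Call the last integral $e(K)$. By \eqref{eq:lens}, $e(K)\ge w$ once $|K|$ exceeds an absolute constant $K_0$. The triangle inequality gives $e(K)\ge j^{-2}e(jK)$ for integers $j\ge1$. Take $j=\lceil K_0/|K|\rceil$.
\end{proof}

\subsection{Trace-norm estimates}

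Let $X,X'$ be self-adjoint. If $\widehat{F'}$ is integrable, Duhamel's formula gives
\begin{equation}\label{eq:duhamel}
 F(X)Y-YF(X')=\frac1{\sqrt{2\pi}}\int\widehat{F'}(s)\int_0^1e^{irsX}(XY-YX')e^{i(1-r)sX'}\dd r\dd s .
\end{equation}
If $\inf X-\sup X'\ge b>0$, then $Y=\int_0^\infty e^{-sX}(XY-YX')e^{sX'}\dd s$. Hence
\begin{equation}\label{eq:separate}
 \|Y\|_1\le b^{-1}\|XY-YX'\|_1 .
\end{equation}

Write $z=(x,y)\in\R\times\R^3$. Given a Hilbert space $\mathfrak h$, let $\mathcal H=L^2(\R^3_y;\mathfrak h)$. On $\mathcal H$ we use $D_l=\partial/\partial y_l$, the Laplacian $\Delta_y$, and the frequency variable $\eta$. A function $X(z)$ with values in operators on $\mathfrak h$ acts on $\mathcal H$ by multiplication for each $x$.

Let $\tn g$ be the norm of an operator $g$ as a map into $L^\infty(\R^3;\mathfrak h)$, with a supremum over $x$ if $g$ depends on $x$. Then $\tn g\le C\|(1-\Delta_y)g\|$. If $T$ is self-adjoint on $\mathfrak h$, a multiplier $g(T,\eta)$ satisfies
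\[
 \tn g^2\le\sup_T\,(2\pi)^{-3}\int|g(T,\eta)|^2\dd\eta .
\]
We shall use
\begin{gather}
 \|Xg\|_{(2)}\le\tn g\|X\|_{(2)},\qquad
 \|g_1^*Xg_2\|_{(1)}\le\tn{g_1}\tn{g_2}\|X\|_{(1)},\label{eq:two}\\
 \|Xg\|_{(1)}\le C\sum_{|\alpha|,|\alpha'|\le2}\|\partial_y^\alpha X\|_{(1)}\tn{D^{\alpha'}g}.\label{eq:one}
\end{gather}
The first bound follows by integrating over $y$, and the second by polar decomposition of $X$. For \eqref{eq:one}, write $Xg=(1-\Delta_y)^{-1}(1-\Delta_y)Xg$, expand by Leibniz's rule, and apply \eqref{eq:two}.

\subsection{A phase bound for the negative index}

Let $\mathcal K$ be a separable Hilbert space. We identify Hermitian forms on $\mathcal K\oplus\mathcal K$ with operators. For a unitary $U$ on $\mathcal K$, define the isometry
\[
 I_U\mathbf e=\Bigl(\frac{U-1}{2i}\mathbf e,\ \frac{U+1}2\mathbf e\Bigr).
\]
The next lemma is a form of the Sturm comparison theorem.

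\begin{lemma}\label{lem:prufer}
For $x\in[x_0,x_1]$, let $\mathscr L(x)$ and $\mathscr H(x)$ be Hermitian forms on $\mathcal K\oplus\mathcal K$, and let $\beta(x)$ be self-adjoint on $\mathcal K$, all measurable in $x$. Suppose that $\|\mathscr L\|_1$ and $\|\beta\|$ are bounded, that $\|\mathscr H\|_{(1)}<\infty$, and that
\[
 \mathscr L(0,\bp)\ge0,\qquad
 \mathscr H(\bq,\bp)\le2\langle\bp,\beta\bp\rangle-\mathscr L(\bq,\beta\bp).
\]
Let $U$ be the unitary solution of
\begin{equation}\label{eq:riccati}
 U'=2iU\,I_U^*\mathscr HI_U,\qquad U(x_0)=-1 .
\end{equation}
Then the negative index of $\int\mathscr L(\bq,\bq')\dd x$ on $H^1(x_0,x_1;\mathcal K)$ is at least
\begin{equation}\label{eq:totalphase}
 \frac1\pi\int_{x_0}^{x_1}\Tr\bigl(I_U^*\mathscr HI_U\bigr)\dd x .
\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $\dim\mathcal K<\infty$ and that $\mathscr L(0,\cdot)$ is uniformly positive definite. Consider the matrix solution of
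\[
 \Xi'=\begin{pmatrix}0&1\\-1&0\end{pmatrix}\mathscr H\,\Xi,\qquad
 \Xi=\binom{\bq}{\bp},\qquad \Xi(x_0)=\binom10 .
\]
Then $U=(\bp+i\bq)(\bp-i\bq)^{-1}$ solves \eqref{eq:riccati}, and \eqref{eq:totalphase} is the increment of $(2\pi)^{-1}\arg\det U$. Multiply $\Xi$ on the right by a constant matrix so that $\Xi(x_1)=I_{U(x_1)}$. Under a variation $\dot{\mathscr H}$, the Wronskian of $\Xi$ with its variation shows that this argument changes by $2\int\Tr(\Xi^*\dot{\mathscr H}\Xi)\dd x$. Thus \eqref{eq:totalphase} increases with $\mathscr H$. We may therefore replace $\mathscr H$ by the larger form
\[
 \sup_{\mathbf v}\bigl(2\re\langle\bp,\mathbf v\rangle-\mathscr L(\bq,\mathbf v)\bigr).
\]
The system is then the Euler--Lagrange equation, with natural boundary condition $\bp=0$.

Add $\mu\|\bq\|^2$ to $\mathscr L$, where $\mu\ge0$. Choose arguments $\theta_j(x,\mu)$ of the eigenvalues of $-U$ that are continuous and vanish at $x=x_0$. For large $\mu$ the Lagrangian is positive definite. Integration by parts then gives $\bp\bq^{-1}>0$ for $x>x_0$, so all $\theta_j(x_1,\mu)$ lie in $(-\pi,0)$. For any $\mu$, the number of $\theta_j(x_1,\mu)$ in $2\pi\mathbb Z$ is the multiplicity of $-\mu$ as an eigenvalue. Decreasing $\mu$ to zero, we find at least $\sum_j\theta_j(x_1,0)/2\pi$ negative eigenvalues. This is the claim.

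In general, take projections $\Pi_r\to1$ of rank $r$. On their ranges put
\[
 \mathscr L_r(\bq,\mathbf v)=\mathscr L(\bq,\mathbf v)+r^{-2}\|\mathbf v\|^2,\qquad
 \mathscr H_r=\mathscr H(\bq,\bp)+\mathscr L(\bq,\beta\bp)-\mathscr L_r(\bq,\Pi_r\beta\bp).
\]
The first case applies with $\Pi_r\beta\Pi_r$ in place of $\beta$, and the index for $\mathscr L_r$ is at most that for $\mathscr L$. Extended by zero, $\mathscr H_r$ tends to $\mathscr H$ in $\|\cdot\|_{(1)}$. By Gronwall's inequality the solutions of \eqref{eq:riccati} converge uniformly in norm, so \eqref{eq:totalphase} converges.
\end{proof}

\section{The thin part of the domain}\label{sec:thin}

We cut $\Omega$ along a level set of its local density $\rho$. The cut must cost little, with a constant independent of the dimension.

Let $\Phi$ be the standard normal distribution function, and put $\ell=\Phi^{-1}(\rho)$. Then $|\nabla\ell|\le\sqrt5$; compare \cite{BL}. Indeed, if $\mathsf G$ is a standard Gaussian vector and $e$ is a unit vector, then
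\[
 \partial_e\rho=\sqrt5\;\mathbb E\bigl[\chi(\cdot+\mathsf G/\sqrt5)\,\mathsf G\cdot e\bigr].
\]
Among events of probability $\rho$, a half-space maximizes this expectation, with value $\Phi'(\ell)$.

Let $j_0\ge1$ be an absolute constant, chosen below. The layers $\{|\ell+j|<1\}$ with $j=j_0,j_0+2,\dots$ are disjoint and lie in $\{\rho<1/2\}$. By \eqref{eq:perimeter}, their intersections with $\Omega$ have total measure at most $2\cP$. Fix such a $j\le j_0+4/\varepsilon$ with
\begin{equation}\label{eq:layer}
 \bigl|\Omega\cap\{|\ell+j|<1\}\bigr|\le\varepsilon\cP .
\end{equation}
Fix a smooth nondecreasing function $\Upsilon$, equal to $0$ on $(-\infty,0]$ and to $\pi/2$ on $[1,\infty)$. Define
\[
 \theta=\Upsilon(\ell+j),\quad \zeta_1=\sin\theta,\quad \zeta_2=\sin\Upsilon(-\ell-j),\quad
 \zeta=\sin\Upsilon(\ell+j+1),\quad \chi_i=\chi\zeta_i^2 .
\]
The gradients of $\theta,\zeta_1,\zeta_2,\zeta$ are bounded by an absolute constant. Since $\rho$ vanishes at infinity, $\theta$ and $\zeta$ have compact support. Moreover, $\zeta=1$ on the support of $\theta$.

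The functions $\chi_1-\zeta$, $\zeta-\zeta^2$ and $\nabla\zeta$ vanish outside a set on which $|\chi-\rho|\ge c_\varepsilon$. Also $\|\Delta\rho\|_2^2\le C\cP$ by \eqref{eq:perimeter}. As $\zeta$ is a smooth function of $\rho$, we obtain
\begin{equation}\label{eq:zeta}
 \|\chi_1-\zeta\|_1+\|\zeta-\zeta^2\|_1+\|\nabla\zeta\|_1+\|\Delta\zeta\|_2^2+\mathcal E(\zeta)+\mathcal E(\chi_1)\le C_\varepsilon\cP .
\end{equation}

Let $n_i$ be the negative index of $f\mapsto\mathfrak q[\zeta_if]$ on $H^1(\R^d)$. Since $\zeta_1\zeta_2=0$,
\begin{equation}\label{eq:split}
 \mathcal M_\Omega(d)\ge n_1+n_2 .
\end{equation}

\begin{proposition}\label{prop:thin}
If $j_0$ is large enough, then $n_2\ge2w\int\chi_2-C\varepsilon\Sigma$.
\end{proposition}

\begin{proof}
Let $f$ have Fourier support in the ball of radius $\sqrt d$. Integration by parts gives
\begin{equation}\label{eq:parts}
 -\mathfrak q[\zeta_2f]=\Bigl\langle f,\Bigl(\tfrac12\{d+\Delta,\chi_2\}-\tfrac12(\Delta\chi_2)+\dv(\chi\zeta_2\nabla\zeta_2)-\chi|\nabla\zeta_2|^2\Bigr)f\Bigr\rangle ,
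\end{equation}
where the derivatives of the coefficients are distributions. This defines a trace-class operator $X$ on such functions. By \eqref{eq:layer},
\[
 \Tr X=w\Bigl(\frac{2d}{d+2}\int\chi_2-\int\chi|\nabla\zeta_2|^2\Bigr)\ge\frac32w\int\chi_2-C\varepsilon\Sigma .
\]
Applying \eqref{eq:lens} to the Fourier kernel of $X$ gives
\[
 \Tr X^2\le Cw\Bigl(\int\chi_2\,e^{\Delta/10}\chi_2+\varepsilon\cP\Bigr)\le Cw\,\Phi(-j_0)\int\chi_2+C\varepsilon\Sigma .
\]
Here we used $e^{\Delta/10}\chi_2\le\rho\le\Phi(-j_0)$ on the support of $\chi_2$. Choose $j_0$ so that $C\Phi(-j_0)\le1$. Since $2t-t^2\le\one_{\{t>0\}}$, we have $n_2\ge\Tr(2X-X^2)$.
\end{proof}

\section{A comparison problem in four variables}\label{sec:model}

It remains to estimate $n_1$. Split $\R^d=\R^4_z\times\R^{d-4}$. A prime on a derivative or frequency refers to the first factor, and a double prime to the second. Set
\[
 N=\lceil(\log d)^{2/3}\rceil,\qquad L=(\log d)^2,\qquad \hbar=d^{-1/3}.
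\]
Thus $e^N\lesssim1$ and $L\lesssim1$, while $e^{-N^2}$ and $e^{-L}$ are $O(d^{-\infty})$.

\subsection{Choice of coordinates}

Let $\mathbf f=(\chi_1,\ \chi\zeta_1\nabla\zeta_1,\ \chi|\nabla\theta|^2,\ \chi\nabla\theta\otimes\nabla\theta)$, with the Euclidean norm on its values. By \eqref{eq:layer} and \eqref{eq:zeta}, $\mathcal E(\mathbf f)\le C\cP$.

\begin{lemma}\label{lem:rotate}
The orthogonal splitting can be chosen so that
\begin{gather}
 \|\nabla'\zeta\|_1\le Cd^{-1/2}\cP,\qquad \int\chi|\nabla'\theta|^2\le C\cP/d,\label{eq:rot1}\\
 \int|\hat\chi_1|^2\min\{1,|K''|^2\}\dd K\ge\mathcal E(\chi_1)-C\cP/d,\label{eq:rot2}\\
 \int|\hat{\mathbf f}|^2\min\{2,|K'|/\hbar\}^{2N}e^{-|K''|^2/20}\dd K=O(d^{-\infty})\cP .\label{eq:rot3}
\end{gather}
\end{lemma}

\begin{proof}
Choose the four-dimensional subspace uniformly at random. For a fixed vector $K$ and an integer $k\ge1$,
\[
 \mathbb E|K'|^{2k}\le(Ck/d)^k|K|^{2k}.
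\]
This gives \eqref{eq:rot1} in expectation. It also gives \eqref{eq:rot2} in expectation, because
\[
 0\le\min\{1,|K|^2\}-\min\{1,|K''|^2\}\le\min\{1,|K|^2\}\,|K'|^2/|K|^2 .
\]
For $|K|\le d^{1/12}$, the weight in \eqref{eq:rot3} has expectation at most $(CNd^{-1/6})^N\min\{1,|K|^2\}$. For larger $|K|$, separate the event $|K''|\le|K|/2$. The expectation is then at most $4^N\bigl((CN/d)^N+e^{-d^{1/6}/80}\bigr)$. Markov's inequality provides one subspace satisfying all four bounds.
\end{proof}

\subsection{The comparison form}

On $L^2(\R^{d-4})$ let
\[
 T=d+\Delta'',\qquad Q=\one_{\{T>-3M\}},\qquad \mathfrak h=\operatorname{ran}Q .
\]
For a function $f$ on $\R^d$, put $f_Q(z)=Qf(z,\cdot)Q$. Let $\varphi=\varphi(T)$ be a smooth cutoff with values in $[0,1]$, equal to $1$ for $T\ge-M$ and to $0$ for $T\le-2M$. Define
\begin{gather*}
 g_0=\chi|\nabla\theta|^2+\delta^{-1}\chi|\nabla'\theta|^2,\qquad
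 g=\tfrac12\Delta''\chi_1-\dv''(\chi\zeta_1\nabla''\zeta_1)+g_0,\\
 R=\varphi(\chi_1)_Q\varphi,\qquad R_\delta=\delta+(1-\delta)R,\qquad
 B=\tfrac12\{T,R\}-\varphi g_Q\varphi .
\end{gather*}
For $v\in H^1(\R^4;\mathfrak h)$ we have
\begin{equation}\label{eq:comparison}
 \mathfrak q[\zeta_1\varphi v]\le\int_{\R^4}\bigl(\langle\nabla'v,R_\delta\nabla'v\rangle-\langle v,Bv\rangle\bigr)\dd z .
\end{equation}
In the last $d-4$ variables this is the computation \eqref{eq:parts}, together with $|\nabla''\zeta_1|\le|\nabla\theta|$. In the first four, Cauchy--Schwarz gives
\[
 |\nabla'(\zeta_1f)|^2\le(\sin^2\theta+\delta\cos^2\theta)\bigl(|\nabla'f|^2+\delta^{-1}|\nabla'\theta|^2|f|^2\bigr).
\]

The operator $f_Q(z)$ is an integral of rank-one operators, one for each point of $\R^{d-4}$. So is $[T,f_Q]=Q(\nabla''\cdot(\nabla''f)+(\nabla''f)\cdot\nabla'')Q$, term by term. Hence \eqref{eq:tail} gives
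\begin{equation}\label{eq:toeplitz1}
 \|f_Q\|_{(1)}\le Cw\|f\|_1,\qquad \|[T,f_Q]\|_{(1)}\le Cw\|\nabla''f\|_1 .
\end{equation}
Both bounds gain a factor $O(d^{-\infty})$ if the operator is multiplied on either side by $\one_{\{T>\lambda L\}}$, with $\lambda>0$ fixed. From \eqref{eq:lens},
\begin{equation}\label{eq:toeplitz2}
 \|f_Q\|_{(2)}^2\le Cw\int|\hat f(K)|^2e^{-|K''|^2/10}\dd K .
\end{equation}

\subsection{Classes of coefficients}

Consider smooth functions $X(z)$ with values in operators on $\mathfrak h$, each derivative of which has operator norm at most $d^C$. The following conditions are required for every fixed multi-index $\alpha$ and every fixed $\lambda>0$.
\begin{itemize}
\item $X$ is \emph{negligible} if $\|\partial^\alpha X\|_{(1)}=O(d^{-\infty})\Sigma$.
\item $X\in\cJ$ if $\|\partial^\alpha X\|_{(1)}\lesssim\Sigma$, and both $\one_{\{T>\lambda L\}}X$ and $X\one_{\{T>\lambda L\}}$ are negligible.
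\item $X\in\cA$ if $\sup_z\|\partial^\alpha X\|\lesssim\hbar^{|\alpha|}$, and both $[T,X]$ and $\hbar^{-1}\nabla'X$ belong to $\cJ$.
\end{itemize}
Elements of $\cJ$ have the size of the boundary, and elements of $\cA$ vary slowly. We write $X\equiv Y$ when $X-Y\in\cJ$.

\begin{lemma}\label{lem:algebra}
\leavevmode
\begin{enumerate}
\item[(a)] Let $k$ be smooth, constant on $(-\infty,\lambda L]$, and satisfy $|k'|+|k''|\le d^C$. Then $[k(T),X]$ is negligible for every $X\in\cA$.
\item[(b)] The class $\cA$ is an algebra. The class $\cJ$ is stable under multiplication, on either side, by $\cA$ and by $T$.
\item[(c)] Let $F$ be a fixed smooth function with $F'$ compactly supported. Let $X,X',Y\in\cA$, with $X,X'$ self-adjoint. Then $F(X)\in\cA$ and $[F(T),Y]\in\cJ$. If $XY\equiv YX'$, then $F(X)Y\equiv YF(X')$.
\end{enumerate}
\end{lemma}

\begin{proof}
The compression of $[k(T),X]$ to $\{T\le\lambda L\}$ vanishes. Its other blocks are negligible by \eqref{eq:duhamel}, which proves (a).

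Take $k=0$ below $\lambda L/2$ and $k=1$ above $\lambda L$. For $X\in\cA$ and $Y\in\cJ$, the product $k(T)XY=Xk(T)Y+[k(T),X]Y$ is negligible. The same holds on the other side, so $XY,YX\in\cJ$. For multiplication by $T$, split at $T=L$. Leibniz's rule now gives the rest of (b).

By \eqref{eq:duhamel}, $[k(T),e^{isX}]$ is negligible with bounds polynomial in $s$. Hence multiplication by $e^{isX}$ preserves $\cJ$ with bounds polynomial in $s$. Another use of \eqref{eq:duhamel}, and of its version for derivatives, proves (c).
\end{proof}

A bounded, compactly supported, self-adjoint function $V(z)$, not necessarily smooth, is called \emph{weak} if
\begin{equation}\label{eq:weakdef}
 \|V\|_{(1)}\le d^C\Sigma,\qquad \|V\|_{(2)}^2=O(d^{-\infty})\Sigma .
\end{equation}
Sparse small holes produce terms of this kind. Their trace norm may be much larger than the surplus we seek.

\subsection{Separating the slow and weak parts}

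Let $\Theta_0$ be convolution in $z$ with $\hbar^4\vartheta(\hbar z)$, where $\vartheta$ is a smooth probability density supported in the unit ball. Put $\Theta=1-(1-\Theta_0)^N$. The kernel of $\Theta$ has integral one and is supported in $|z|\le N/\hbar$. Its derivatives have $L^1$ norm $\lesssim\hbar^{|\alpha|}$. Define
\[
 P=(\Theta_0\zeta)_Q,\qquad \bar R=\Theta R .
\]
Then $0\le P\le1$. The operator $P$ will serve as an approximate projection onto the interior of $\Omega$.

\begin{lemma}\label{lem:smooth}
We have $P,\bar R\in\cA$, $\bar R\equiv\varphi^2P$, and $\varphi^2P^2\equiv\varphi^2P$. The difference $R-\bar R$ is weak. There is a real function $\bar g$, compactly supported in $z$, such that $\bar g_Q\in\cA\cap\cJ$ and $(g-\bar g)_Q$ is weak.
\end{lemma}

\begin{proof}
Write $\bar\zeta=\Theta_0\zeta$. By \eqref{eq:zeta} and \eqref{eq:rot1}, the functions $\chi_1$, $\Theta\chi_1$, $\zeta$ and $\bar\zeta$ differ from each other by $\lesssim\cP$ in $L^1$. All $z$-derivatives of positive order of $\bar\zeta$ and of $\Theta\chi_1=\Theta(\chi_1-\zeta)+\Theta\zeta$ have $L^1$ norm $\lesssim\hbar\cP$. Thus \eqref{eq:toeplitz1} gives $P,\bar R\in\cA$ and $\bar R\equiv\varphi P\varphi\equiv\varphi^2P$. Next,
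\[
 \varphi(P-P^2)\varphi=\varphi(\bar\zeta-\bar\zeta^2)_Q\varphi+\varphi\bar\zeta(1-Q)\bar\zeta\varphi .
\]
The first term is in $\cJ$ by \eqref{eq:toeplitz1}. By \eqref{eq:jump},
\[
 \|(1-Q)(\partial^\alpha\bar\zeta)\varphi\|_{(2)}^2\le C_\alpha w\,\mathcal E(\zeta).
\]
A further factor $\one_{\{T>\lambda L\}}$ on the right gains $O(d^{-\infty})$, by \eqref{eq:tail} and Cauchy--Schwarz. So the second term is in $\cJ$ too.

The symbol of $1-\Theta$ is bounded by $\min\{2,|K'|/\hbar\}^N$, and $|\hat g|\le C(1+|K''|^2)|\hat{\mathbf f}|$. By \eqref{eq:toeplitz2} and \eqref{eq:rot3}, both $R-\bar R$ and $((1-\Theta)g)_Q$ satisfy the second condition in \eqref{eq:weakdef}. In particular, $R-\bar R$ is weak.

To construct $\bar g$, write
\[
 g=\Delta''f_2+\dv''f_1+g_0,\qquad f_2=\tfrac12(\chi_1-\zeta),\qquad f_1=\tfrac12\nabla''\zeta-\chi\zeta_1\nabla''\zeta_1 .
\]
Each of $f_2,f_1,g_0$ is bounded by $C$ and has $L^1$ norm at most $C\cP$. Letting the derivatives fall on $Q$ gives $\|g_Q\|_{(1)}\le Cd\,\Sigma$.

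Let $1<r<\infty$, with conjugate exponent $r^*$. H\"older's inequality for one Gaussian coordinate gives
\[
 |\nabla''e^{\tau\Delta''}f|\le C\sqrt{r^*/\tau}\,\bigl(e^{\tau\Delta''}|f|^r\bigr)^{1/r}.
\]
By duality and the semigroup property, $\dv''e^{\tau\Delta''}$ and $\Delta''e^{\tau\Delta''}$ also have dimension-free bounds on $L^r$. With $\tau=e^{-N}$, the function $g_*=\bigl(1-(1-e^{\tau\Delta''})^N\bigr)g$ therefore satisfies
\begin{equation}\label{eq:Lr}
 \|g_*\|_r\le C(r+r^*)(2e)^N\cP^{1/r}.
\end{equation}
Since $(\tau|K''|^2)^{2N}e^{-|K''|^2/20}\le(40N\tau)^{2N}$, we have $\|(g-g_*)_Q\|_{(2)}^2=O(d^{-\infty})\Sigma$.

Let $g_{**}$ equal $g_*$ where $e^{-N^2}\le|g_*|\le e^{2N}$, and zero elsewhere. Using $r=1+1/N$ in \eqref{eq:Lr} gives $\|g_{**}\|_1\lesssim\cP$. Using $r=3/2$ for the small values and $r=N^2$ for the large ones gives $\|g_*-g_{**}\|_2^2=O(d^{-\infty})\cP$. Put $\bar g=\Theta g_{**}$. Then $\bar g_Q\in\cA\cap\cJ$ by \eqref{eq:toeplitz1}. The decomposition $g-\bar g=(1-\Theta)g+\Theta(g-g_{**})$ shows that $(g-\bar g)_Q$ is weak.
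\end{proof}

We now normalize the kinetic term. Fix a smooth function $G\ge\delta/2$, equal to $1$ outside a compact set, with $G(t)=\delta+(1-\delta)t$ on $[0,1]$. Put
\begin{equation}\label{eq:model}
\begin{gathered}
 S=G(\bar R)^{-1/2},\qquad A=S\bigl(\tfrac12\{T,\bar R\}-\varphi\bar g_Q\varphi\bigr)S,\qquad T_0=\frac{T\varphi^2}{G(\varphi^2)},\\
 V_0=A-SBS,\qquad V_1=SR_\delta S-1=S\bigl(G(R)-G(\bar R)\bigr)S .
\end{gathered}
\end{equation}
Then $S^{\pm1}\in\cA$, the functions $V_0$ and $V_1$ are weak, and $(T_0)_+=T_+$.

The norm of $A$ can be of order $d$, so we also need a truncated version. Let $\hat T\le3L$ be a smooth truncation of $T$, equal to $T$ for $T\le2L$. Define $\hat A$ and $\hat T_0$ by replacing the explicit factor $T$ by $\hat T$ in \eqref{eq:model}. Finally, put
\[
 h=\cos\Upsilon(T/L-1),\qquad \tilde h=\sin\Upsilon(T/L-1).
\]

\begin{lemma}\label{lem:relations}
We have $\hat A\in\cA$ and
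\begin{equation}\label{eq:relations}
 S^{\pm1}P\equiv PG(\varphi^2)^{\mp1/2},\qquad \hat AP\equiv P\hat T_0,\qquad \hat A(1-P)\equiv0 .
\end{equation}
The operators $Ah-h\hat A$, $A\tilde hP-\tilde hPT_0$ and $A\tilde h(1-P)$ are negligible.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:smooth} gives $\bar RP\equiv P\varphi^2$ and $\bar R(1-P)\equiv0$. Lemma~\ref{lem:algebra}(c) then gives the first relation, and also $S(1-P)\equiv\delta^{-1/2}(1-P)$. The other two relations follow by multiplication. Likewise $S\bar RS\equiv P\varphi^2/G(\varphi^2)$.

By Lemma~\ref{lem:algebra}(a), the operators $h$, $\tilde h$ and $T-\hat T$ commute with $\cA$ up to negligible terms. The last two make every element of $\cJ$ negligible. Hence $A-\hat A-(T-\hat T)P$ is negligible. Since $(T-\hat T)h=0$, the last assertion follows from \eqref{eq:relations}.
\end{proof}

\section{Cancellation for weak perturbations}\label{sec:weak}

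In free space the unitary $U$ of Lemma~\ref{lem:prufer} evolves by $U'=i(\kappa U+U\kappa)$, where
\[
 \kappa=\sqrt{(T-|\eta|^2)_+}\,.
\]
We show that an operator which follows this evolution, up to an error of bounded total trace norm, correlates very little with a weak potential.

\begin{proposition}\label{prop:weak}
Fix $k\ge1$, and let $\Pi$ be the projection onto $\{T-|\eta|^2\ge d^{-k}\}$ in $\mathcal H$. Let $Y(x)=\Pi Y(x)\Pi$ be compactly supported and absolutely continuous in trace norm, with $\|Y\|\le1$. Put
\[
 E=Y'-i(\kappa Y+Y\kappa).
\]
Then, for every bounded, compactly supported, self-adjoint $V(z)$ with $\|V\|_{(1)}<\infty$,
\[
 \Bigl|\int\Tr(VY)\dd x\Bigr|\le d^{C}\Bigl(\|E\|_{(1)}\|V\|_{(1)}\|V\|_{(2)}^2\Bigr)^{1/3},\qquad C=C(k).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: separation of velocities.}
Let $\lambda\ge d^{k+1}$ be a fixed power of $d$ that bounds the $\eta$-derivatives of $\kappa$ of orders one to five on $\{T-|\eta|^2\ge d^{-k}/2\}$. The velocity $\mathsf v=\nabla_\eta\kappa$ satisfies $\nabla_\eta\mathsf v\le-\lambda^{-1}$ there.

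Partition $\{(\mathsf v,\mathsf v')\in\R^6:\mathsf v+\mathsf v'\ne0\}$ into products $I\times I'$ of dyadic cubes of equal side $s$, with
\[
 \lambda^3s\le\operatorname{dist}(I,-I')\le4\lambda^3s .
\]
Only pairs meeting $\{|\mathsf v|,|\mathsf v'|\le\lambda\}$ matter. Thus $s\le2\lambda^{-2}$, and there are at most $d^Cs^{-3}$ pairs of side $s$. Put
\[
 \Pi_I=\Pi\one_{\{\mathsf v\in I\}},\qquad Y_{II'}=\Pi_IY\Pi_{I'},\qquad E_{II'}=\Pi_IE\Pi_{I'} .
\]
Then $Y=\sum Y_{II'}$ in Hilbert--Schmidt norm.

Let $\varrho=2\lambda s$. For each value of $T$, choose measurably a point $\eta_I(T)$ at which the symbol of $\Pi_I$ is one. All such points lie within $\varrho$ of $\eta_I(T)$. Let $\xi$ be a smooth cutoff, equal to one on the unit ball and supported in the ball of radius two. Put $\xi_I=\xi((\eta-\eta_I)/\varrho)$. With $\kappa^{\rm lin}$ the tangent plane of $\kappa$ at $\eta_I$, define
\[
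 \kappa_I=\kappa^{\rm lin}+\xi_I(\kappa-\kappa^{\rm lin}).
\]
If there is no point $\eta_I(T)$, let $\xi_I=0$ and let $\kappa_I$ be linear with gradient in $I$. In either case $\xi_I\Pi_I=\Pi_I$ and $\kappa_I\Pi_I=\kappa\Pi_I$. With $F=\xi_IV\xi_{I'}$ we have $\Tr(VY_{II'})=\langle F,Y_{II'}\rangle$, in the Hilbert--Schmidt inner product.

\emph{Step 2: a damped equation.}
Fix $\epsilon>0$. The operator $\xi_I$ is convolution in $y$ with an operator-valued kernel $\check\xi_I$, and $\int\|\check\xi_I\|\le C$. By Cauchy--Schwarz, the multiplication operator
\[
 W(x,y)=\frac C\epsilon\int\frac{\check\xi_I(u)^*\,|V(x,y+u)|\,\check\xi_I(u)}{\|\check\xi_I(u)\|}\dd u
\]
satisfies
\[
 \xi_I|V|\xi_I\le\epsilon W,\qquad \|W\|_{(1)}\le C\epsilon^{-1}\|V\|_{(1)} .
\]
Define $\tilde W$ in the same way from $I'$. Let $Z$ be the Hilbert--Schmidt solution of
\[
 Z'=(i\kappa_I-W)Z+Z(i\kappa_{I'}-\tilde W)+F
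\]
that vanishes for large negative $x$.

We claim that $\|Z\|\le\epsilon$. Fix $x_*$, and solve $f'=(i\kappa_I+W)f$ and $\tilde f'=(-i\kappa_{I'}+\tilde W)\tilde f$ backwards from unit vectors at $x_*$. The integrals of $\langle f,Wf\rangle$ and $\langle\tilde f,\tilde W\tilde f\rangle$ over $x<x_*$ are at most $1/2$. The claim follows from
\[
 \bigl|\langle f,Z\tilde f\rangle'\bigr|=|\langle f,F\tilde f\rangle|\le\epsilon\|W^{1/2}f\|\,\|\tilde W^{1/2}\tilde f\| .
\]

Put $\mathcal D_{II'}=\|W^{1/2}Z\|_{(2)}^2+\|Z\tilde W^{1/2}\|_{(2)}^2$. Integrate the identity
\[
 \langle Z,Y_{II'}\rangle'=\langle F,Y_{II'}\rangle-\langle WZ+Z\tilde W,Y_{II'}\rangle+\langle Z,E_{II'}\rangle .
\]
Since $\tn{\Pi_I}^2\le C\varrho^3$, the bound \eqref{eq:two} gives
\begin{equation}\label{eq:pair}
 \Bigl|\int\Tr(VY_{II'})\dd x\Bigr|\le\epsilon\|E_{II'}\|_{(1)}+C\bigl(\epsilon^{-1}\varrho^3\|V\|_{(1)}\,\mathcal D_{II'}\bigr)^{1/2}.
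\end{equation}

\emph{Step 3: the Morawetz estimate.}
One coordinate of $\mathsf v+\mathsf v'$, say the first, has a constant sign $\pm$ and modulus at least $\lambda^3s/2$ on $I\times I'$. For a kernel $Z(y,y')$, put $r=y_1-y_1'$ and $\langle t\rangle=(1+t^2)^{1/2}$. Let $\mathfrak a$ multiply kernels by
\[
 \mathfrak a(r)=3\pm\arctan(\varrho r)\in[1,5].
\]
Since $W$ and $\tilde W$ are multiplication operators in $y$, the map $\mathfrak a$ commutes with $Z\mapsto WZ$ and with $Z\mapsto Z\tilde W$.

In Fourier variables, $Z\mapsto\kappa_IZ+Z\kappa_{I'}$ is multiplication by $\mathfrak m=\kappa_I(T,\eta)+\kappa_{I'}(T',\eta')$, and $r$ acts as $i(\partial_{\eta_1}+\partial_{\eta_1'})$. Fix $T$, $T'$, $\eta-\eta'$, $\eta_2$ and $\eta_3$. Then $\mathfrak m$ is a function of $\eta_1$, with derivative $\varsigma+e(\eta_1)$. Here $\varsigma$ is a constant with $\pm\varsigma\ge\lambda^2\varrho/4$. The function $e$ is supported in two intervals of length $4\varrho$, and $|e^{(l)}|\le C\lambda\varrho^{1-l}$ for $l\le4$.

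Therefore $i[\mathfrak a,\mathfrak m]$ equals $-|\varsigma|\varrho\langle\varrho r\rangle^{-2}$ plus an operator whose kernel is bounded by
\[
 C\lambda\varrho^2\langle\varrho(r-\tilde r)\rangle^{-4}\Bigl|\frac{\mathfrak a(r)-\mathfrak a(\tilde r)}{r-\tilde r}\Bigr|
 \le\frac{C\lambda\varrho^3}{\langle\varrho r\rangle\langle\varrho\tilde r\rangle\langle\varrho(r-\tilde r)\rangle^2}.
\]
Schur's test gives
\[
 i[\mathfrak a,\mathfrak m]\le-(\lambda^2/4-C\lambda)\varrho^2\langle\varrho r\rangle^{-2}\le-\varrho^2\langle\varrho r\rangle^{-2}.
\]
Consequently,
\begin{align*}
 \langle Z,\mathfrak aZ\rangle'\le{}&-\varrho^2\|\langle\varrho r\rangle^{-1}Z\|_2^2-2\|W^{1/2}Z\|_2^2-2\|Z\tilde W^{1/2}\|_2^2\\
 &+10\|\langle\varrho r\rangle F\|_2\|\langle\varrho r\rangle^{-1}Z\|_2 .
\end{align*}
Completing the square and integrating yields
\[
 \mathcal D_{II'}\le C\varrho^{-2}\|\langle\varrho r\rangle F\|_{(2)}^2 .
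\]

\emph{Step 4: summation.}
The Fourier kernel of $F$ is a constant times $\xi_I(T,\eta)\hat V(x,\eta-\eta')\xi_{I'}(T',\eta')$. The operator $\varrho r$ differentiates only the two cutoffs, and leaves them bounded. On their support $|\mathsf v+\mathsf v'|\le C\lambda^3s$, and for fixed $s$ these supports overlap at most $d^C$ times. For fixed $T$, $T'$ and $\eta-\eta'$, the bound $\nabla_\eta\mathsf v\le-\lambda^{-1}$ confines $\eta$ to a set of diameter $C\lambda^4s$. As $\eta\in\R^3$, summing over the pairs of side $s$ gives
\[
 \sum\mathcal D_{II'}\le d^C\varrho^{-2}s^3\|V\|_{(2)}^2\le d^Cs\,\|V\|_{(2)}^2 .
\]

Group these pairs according to the sum of the centres of $I$ and $I'$. There are at most $d^C$ groups. Within a group the projections $\Pi_I$ are mutually orthogonal, and so are the $\Pi_{I'}$. Hence $\sum\|E_{II'}\|_{(1)}\le d^C\|E\|_{(1)}$. By \eqref{eq:pair} and Cauchy--Schwarz, the pairs of side $s$ contribute at most
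\[
 d^C\Bigl(\epsilon\|E\|_{(1)}+\bigl(s\|V\|_{(1)}/\epsilon\bigr)^{1/2}\|V\|_{(2)}\Bigr).
\]
Optimizing in $\epsilon$ gives $s^{1/3}$ times the asserted bound. Sum over dyadic $s\le1$.
\end{proof}

\section{Uniform phase estimates}\label{sec:phase}

This section proves that the four variables $z$ may be frozen, and that the weak terms enter only to first order.

\begin{proposition}\label{prop:phase}
As $d\to\infty$,
\[
 32\pi^2\,n_1\ge\int_{\R^4}\Tr\bigl(A_+^2-2V_0PT_+-2V_1PT_+^2\bigr)\dd z-o(\Sigma).
\]
\end{proposition}

On $\mathcal H$ consider the operators
\[
 H=A+\Delta_y,\qquad H_1=\hat A+\Delta_y,\qquad H_2=\hat T_0+\Delta_y,\qquad H_3=T_0+\Delta_y .
\]
The first two depend on $x$. Let $a$ be a power of two comparable to $d^{-c}$. We choose the absolute constant $c>0$ so small that
\begin{equation}\label{eq:a}
 d^{1/4}\hbar\,a^{-C}\le a
\end{equation}
for the finitely many absolute exponents $C$ that occur below in powers of $a$. Any quantity that is $\lesssim a^{1/4}\Sigma$ is then $o(\Sigma)$.

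\subsection{The local spectral density}

Call a smooth function $F$ \emph{tame} if it is supported in a compact interval $[a/2,L_1]$ with $L_1\lesssim1$, and $|F^{(l)}|\lesssim a^{-l-1}$ for each $l$. Since $\|\hat A\|\lesssim1$, a function of $H_1$ can always be cut off above such an $L_1$. The derivatives of $\hat A$ are $\lesssim1$, so elliptic regularity gives $\tn{D^\alpha F(H_1)}\lesssim a^{-1}$ for tame $F$. Put
\[
 F^\sharp(t)=(2\pi)^{-3}\int_{\R^3}F(t-|\eta|^2)\dd\eta .
\]

\begin{lemma}\label{lem:freeze}
For tame $F$, the difference $E(z)=F(H_1(x))(y,y)-F^\sharp(\hat A(z))$ satisfies
\[
 \sup_z\|E\|\lesssim a,\qquad \|E\|_{(1)}\lesssim a\Sigma .
\]
\end{lemma}

\begin{proof}
Fix $z=(x,y)$. Let $\lambda$ be non-real with $|\lambda|\lesssim1$, and put $\mu=\min\{1,|\im\lambda|\}$. The resolvent $\mathcal G_0$ of the frozen operator $\hat A(z)+\Delta_y$ has the kernel
\[
 (4\pi r)^{-1}\exp\Bigl(-r\sqrt{\lambda-\hat A(z)}\Bigr)
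\]
at distance $r$. Its norm is at most $r^{-1}e^{-\mu r/L_2}$ for some $L_2\lesssim1$. Expand the resolvent $\mathcal G$ of $H_1$ twice about $(1-\Delta_y)^{-1}$. This shows that its kernel has norm $\lesssim r^{-1}+\mu^{-1}$. Now
\[
 (\mathcal G-\mathcal G_0)(y,y)=\int\mathcal G(y,y+u)\bigl(\hat A(x,y+u)-\hat A(x,y)\bigr)\mathcal G_0(y+u,y)\dd u .
\]
The middle factor is $\lesssim\hbar|u|$ in operator norm and $\lesssim\hbar|u|\Sigma$ in $\|\cdot\|_{(1)}$. The left side is therefore $\lesssim\hbar\mu^{-4}$ and $\lesssim\hbar\mu^{-4}\Sigma$ in these two norms. The Helffer--Sj\"ostrand formula \cite[Section~2.2]{Davies} expresses $F$ as an integral of resolvents, and converts $\mu^{-4}$ into a bound by finitely many derivatives of $F$. This gives $\hbar a^{-C}$ and $\hbar a^{-C}\Sigma$. Apply \eqref{eq:a}.
\end{proof}

For dyadic $b>0$, put $\Pi_b^i=\one_{[b,2b)}(H_i)$. Then
\begin{equation}\label{eq:wegner}
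 \tn{\Pi^1_b}^2\lesssim b\quad(b\ge a),\qquad \tn{D^\alpha\Pi^2_b}^2\lesssim b,\qquad \tn{D^\alpha\Pi^3_b}^2\le d^Cb .
\end{equation}
The first bound is Lemma~\ref{lem:freeze} for a smooth majorant of $\one_{[b,2b)}$. The others hold for all $b$, since $\{b\le t-|\eta|^2<2b\}$ has volume at most $Cb\sqrt{t_+}$.

\subsection{The trial functions}

Put $\psi(t)=\sin\Upsilon(t/a-1)$ and $\tilde\psi(t)=\cos\Upsilon(t/a-1)$. Set
\[
 (C_1,C_2,C_3)=(h,\ hP,\ \tilde hP),\qquad
 (\psi_1,\psi_2,\psi_3)=(\psi,\ \tilde\psi\one_{(0,\infty)},\ \one_{(0,\infty)}).
\]
Let $\mathcal K=\mathcal H^3$. Define the row operator $J=(J_1,J_2,J_3)\colon\mathcal K\to\mathcal H$ by
\[
 J_i=C_i\,g_i,\qquad g_i=\psi_i(H_i)H_i^{-1/4}.
\]
The first component follows the modes of the cross-section at $x$. The second uses free waves near the threshold, where those modes would not vary slowly. The third uses free waves for the large values of $T$. Put
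\begin{gather*}
 \beta=\operatorname{diag}\Bigl(\sqrt{H_1}\,\one_{[a,\infty)}(H_1),\ \sqrt{H_2}\,\one_{(0,2a)}(H_2),\ \sqrt{(H_3)_+}\Bigr),\\
 \tilde J=J\beta,\qquad \gamma=\tilde J^*\tilde J,\qquad
 Z_0=\partial_xJ+S^{-1}(\partial_xS)J,\qquad Z_l=S^{-1}(\partial_{y_l}S)J .
\end{gather*}
Thus $\tilde J_i=C_i\psi_i(H_i)H_i^{1/4}$.

\begin{lemma}\label{lem:static}
The following estimates hold.
\begin{enumerate}
\item[(a)] $\|J^*HJ-\gamma\|_{(1)}=o(\Sigma)$.
\item[(b)] $\gamma\le\beta+E$ for some $E$ with $\|E\|_{(1)}=o(\Sigma)$.
\item[(c)] $\|\tilde J^*Z_0\|_{(1)}+\sum_{l=1}^3\|(D_lJ)^*Z_l\|_{(1)}+\sum_{l=0}^3\|Z_l\|_{(2)}^2=o(\Sigma)$.
\item[(d)] $32\pi\int\Tr\gamma\dd x=\int\Tr A_+^2\dd z+o(\Sigma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $N_i=HC_i-C_iH_i$. By Lemma~\ref{lem:relations}, $N_1$ is a negligible multiplication operator. Both $N_2$ and $N_3$ have the form $X_0+\sum_lX_lD_l$. The coefficients lie in $\cJ$ for $N_2$ and are negligible for $N_3$.

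On the positive spectral subspaces, put $X=C_i^*HC_k-\sqrt{H_i}\,C_i^*C_k\sqrt{H_k}$. The $(i,k)$ entry of $J^*HJ-\gamma$ is $g_iXg_k$. Direct substitution gives
\[
 \sqrt{H_i}\,X+X\sqrt{H_k}=\sqrt{H_i}\,C_i^*N_k+N_i^*C_k\sqrt{H_k}.
\]
By \eqref{eq:separate},
\[
 \|\Pi_b^iX\Pi^k_{b'}\|_1\le2\|\Pi^i_bC_i^*N_k\Pi^k_{b'}\|_1+2\|\Pi^i_bN_i^*C_k\Pi^k_{b'}\|_1 .
\]
For $i,k\le2$, the bounds \eqref{eq:two} and \eqref{eq:wegner} now give
\[
 \|\Pi^i_b\,g_iXg_k\,\Pi^k_{b'}\|_{(1)}\lesssim(bb')^{1/4}\Sigma .
\]
Here $b,b'\lesssim1$. If one of $i,k$ equals $2$, then also $\min\{b,b'\}\le a$, and the dyadic sum is $\lesssim a^{1/4}\Sigma$. If $i=k=1$, or if one index equals $3$, the coefficients of $C_i^*N_k$ and $C_k^*N_i$ are negligible. The same summation then gives $O(d^{-\infty})\Sigma$.

(b) For $\bp\in\mathcal K$ write $\beta^{1/2}\bp=(r_1,r_2,r_3)$. Since $h^2+\tilde h^2=1$ and $\|P\|\le1$,
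\begin{align*}
 \|\tilde J\bp\|^2
 &\le\|\psi(H_1)r_1+P\tilde\psi(H_2)r_2\|^2+\|\tilde\psi(H_1)r_1-P\psi(H_2)r_2\|^2+\|r_3\|^2\\
 &\le\langle\bp,\beta\bp\rangle+2\re\langle r_1,Xr_2\rangle ,
\end{align*}
where now $X=\psi(H_1)P\tilde\psi(H_2)-\tilde\psi(H_1)P\psi(H_2)$. Only the blocks $\Pi^1_bX\Pi^2_{b'}$ with $b\ge a\ge b'$ matter. They satisfy
\[
 \|\Pi^1_bX\Pi^2_{b'}\|_1\le Cb^{-1}\|\Pi^1_b(H_1P-PH_2)\Pi^2_{b'}\|_1 .
\]
For $b\ge4a$ this follows from \eqref{eq:separate}. For $b\le2a$, use \eqref{eq:duhamel} to move $\psi(H_1)$ and $\tilde\psi(H_1)$ through $P$; the two main terms cancel. The coefficients of $H_1P-PH_2$ lie in $\cJ$. Including the factors $\beta^{1/2}$, we obtain
\[
 \|E\|_{(1)}\lesssim\sum_{b\ge a\ge b'}b^{-1}(bb')^{3/4}\Sigma\lesssim a^{1/2}\Sigma .
\]

(c) We have $\tn{D^\alpha g_i}\lesssim a^{-1}$ for $i\le2$, and $\tn{D^\alpha g_3}\le d^C$. Apart from $h\,\partial_xg_1$, every entry of $Z_l$ has the form $Xg_i$. Here $\|X\|\lesssim\hbar$ and $X\in\hbar\cJ$, and $X$ is negligible if $i=3$. These entries are estimated by \eqref{eq:two} and \eqref{eq:one}.

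For the remaining term, write $g_1=F_1(H_1)F_2(H_1)$ with tame factors. Duhamel's formula reduces $\partial_xg_1$ to the operators $(\partial_x\hat A)F_i(H_1)$ and their adjoints, to which \eqref{eq:one} applies. Altogether,
\[
 \|Z_l\|_{(1)}+\|Z_l\|_{(2)}^2\lesssim\hbar a^{-C}\Sigma .
\]
Since $\|\tilde J\|\le Cd^{1/4}$, condition \eqref{eq:a} handles $\tilde J^*Z_0$. For $(D_lJ)^*Z_l$ use the second bound in \eqref{eq:two}. Entries with an index $3$ again have negligible coefficients.

(d) For $F(t)=\sqrt{t_+}$ we have $F^\sharp(t)=t_+^2/(32\pi)$. Put $k=32\pi(\tilde\psi^2F)^\sharp$. Lemma~\ref{lem:freeze} gives
\[
 32\pi\int\Tr\gamma\dd x=\int\Tr\Bigl[h^2\bigl(\hat A_+^2-k(\hat A)+Pk(\hat T_0)P\bigr)+\tilde h^2PT_+^2P\Bigr]\dd z+o(\Sigma).
\]
By scaling, $k(t)=a^2k_1(t/a)$ for a fixed function $k_1$ with $k_1(0)=0$. This function is a convolution of $\sqrt{t_+}$ with a smoothly truncated copy of itself. Thus $|\widehat{k_1'}(s)|\le C|s|^{-1/2}(1+|s|)^{-3/2}$, and $\|\widehat{k'}\|_1\le Ca$. By \eqref{eq:duhamel} and \eqref{eq:relations}, the operator
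\[
 k(\hat A)-Pk(\hat T_0)P=k(\hat A)(1-P)(1+P)+\bigl(k(\hat A)P-Pk(\hat T_0)\bigr)P
\]
is $\lesssim a\Sigma$ in $\|\cdot\|_{(1)}$.

Finally, apply \eqref{eq:duhamel} to the negligible operators of Lemma~\ref{lem:relations}, using $t_+^2$ cut off outside the spectra. Up to $O(d^{-\infty})\Sigma$ in $\|\cdot\|_{(1)}$, this gives
\[
 A_+^2h=h\hat A_+^2,\qquad A_+^2\tilde h=A_+^2\tilde hP^2=\tilde hPT_+^2P .
\]
Since $\Tr A_+^2=\Tr(hA_+^2h)+\Tr(\tilde hA_+^2\tilde h)$, part (d) follows.
\end{proof}

\subsection{The phase of the comparison problem}

\begin{proof}[Proof of Proposition~\ref{prop:phase}]
\emph{Step 1: application of Lemma~\ref{lem:prufer}.}
The operators $J$, $D_lJ$ and $Z_l$ vanish for large $|x|$. Their Hilbert--Schmidt norms are bounded in $x$, since $P$, $\hat A$ and their derivatives have integrable trace norm. Substitute $v=SJ\bq(x)$ in \eqref{eq:comparison}. The right side becomes $\int\mathscr L(\bq,\bq')\dd x$, where
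\[
 \mathscr L(\bq,\beta\bp)=\sum_{l=0}^3\|\mathcal O_l\|^2-\langle J\bq,AJ\bq\rangle+\mathscr V(\bq,\bp)
\]
and
\begin{gather*}
 \mathcal O_0=\tilde J\bp+Z_0\bq,\qquad \mathcal O_l=(D_lJ+Z_l)\bq\quad(1\le l\le3),\\
 \mathscr V(\bq,\bp)=\langle J\bq,V_0J\bq\rangle+\sum_{l=0}^3\langle\mathcal O_l,V_1\mathcal O_l\rangle .
\end{gather*}
By Lemma~\ref{lem:static}(a)--(c), the hypothesis of Lemma~\ref{lem:prufer} holds with
\[
 \mathscr H=\gamma\oplus\gamma-\mathscr V-\mathscr E,\qquad \|\mathscr E\|_{(1)}=o(\Sigma).
\]
We have $I_U^*(\gamma\oplus\gamma)I_U=\frac12(\gamma+U^*\gamma U)$. Lemma~\ref{lem:static}(d) therefore gives
\begin{equation}\label{eq:n1}
 n_1\ge\frac1{32\pi^2}\int\Tr A_+^2\dd z-\frac1\pi\int\Tr(I_U^*\mathscr VI_U)\dd x-o(\Sigma).
\end{equation}

For the rest of the proof, $X\approx Y$ means $\|X-Y\|_{(1)}\le d^C\Sigma$. Each of $J$, $\tilde J$, $D_lJ$ and $Z_l$ has $\tn\cdot\le d^C$. Hence $\mathscr V\approx0$ by \eqref{eq:two}, and \eqref{eq:riccati} gives
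\begin{equation}\label{eq:Uflow}
 U'\approx i(\gamma U+U\gamma).
\end{equation}

\emph{Step 2: replacement by free waves.}
We use three rules.
\begin{enumerate}
\item[(i)] $[P,F]\approx0$ for smooth $F(T,\eta)$ supported in $|\eta|\le d$, with derivatives at most $d^C$.
\item[(ii)] $P^2F\approx PF$ for such $F$, if it is supported in $T>0$.
\item[(iii)] $F(H_1)\approx PF(H_2)$ and $D_lF(H_1)\approx PD_lF(H_2)$ for tame $F$.
\end{enumerate}
Rule (ii) follows from Lemma~\ref{lem:smooth} and \eqref{eq:one}. For the other two, write $F$ as a product of two functions of the same kind. Apply Duhamel's formula to one factor, and use the other as the cutoff in \eqref{eq:one}. In (i) this involves $[T,P]$ and $\nabla_yP$. In (iii) it involves $H_1P-PH_2$ and $H_1(1-P)-(1-P)\Delta_y$, together with $F(\Delta_y)=0$. All these operators have coefficients in $\cJ$. The extra derivative is allowed because $e^{isH_1}$ has norm $\lesssim1$ on the Sobolev space $H^2$.

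Let $k$ be large and fixed. Let $\iota$ be a smooth function of $H_3$, equal to $0$ below $d^{-k}$ and to $1$ above $2d^{-k}$. Define the row of multipliers
\[
 \varpi=\bigl(h\psi_1(H_3),\ h\psi_2(H_3),\ \tilde h\psi_3(H_3)\bigr),\qquad \varpi\varpi^*=\one_{\{\kappa>0\}} .
\]
To the operators $J$, $D_lJ+Z_l$ and $\tilde J$ associate the symbols
\[
 \sigma=\kappa^{-1/2},\qquad \sigma=i\eta_l\kappa^{-1/2},\qquad \sigma=\kappa^{1/2},
\]
respectively. Recall that $[h,P]$ and $[\tilde h,P]$ are negligible, and that $hH_2=hH_3$. By (i), (iii) and \eqref{eq:two}, each of the three operators equals
\begin{equation}\label{eq:decomp}
 \mathcal C_\sigma+P(1-\iota^2)\sigma\varpi+\mathcal R,\qquad \mathcal C_\sigma=\sigma\iota P\iota\varpi ,
\end{equation}
where $\|\mathcal R\|_{(2)}^2\le d^C\Sigma$ and $\tn{\mathcal R}\le d^C$. The operator $Z_0$ satisfies the same bounds as $\mathcal R$. Using \eqref{eq:one}, we also have $\tilde J\approx P\kappa^{1/2}\varpi$.

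The middle term of \eqref{eq:decomp} has $\tn\cdot\le d^{1-k/4}$. Removing it changes $\mathscr V$ by at most $d^{C-k/4}\Sigma$ in $\|\cdot\|_{(1)}$, with $C$ independent of $k$. Fix $k$ so that this is $o(\Sigma)$. From now on, exponents may depend on $k$. Each term containing $\mathcal R$ or $Z_0$ is bounded by
\[
 d^C\,\Sigma^{1/2}\|V_i\|_{(2)}=O(d^{-\infty})\Sigma .
\]
By the definition of $I_U$, the part of $\int\Tr(I_U^*\mathscr VI_U)\dd x$ that remains is a sum of five terms
\begin{equation}\label{eq:five}
 \frac12\int\Tr(V\mathcal C_\sigma\mathcal C_\sigma^*)\dd x\pm\frac12\re\int\Tr(V\mathcal C_\sigma U\mathcal C_\sigma^*)\dd x .
\end{equation}
Here $V=V_0$ for $\sigma=\kappa^{-1/2}$, and $V=V_1$ for the other four symbols.

\emph{Step 3: the oscillating terms.}
We have $\partial_x\mathcal C_\sigma\approx0$. By (i) and (ii),
\[
 \mathcal C_\sigma\gamma\approx\sigma\iota P\,(\iota\kappa^{1/2})P^2\kappa^{1/2}\varpi
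 \approx\sigma\iota P^3\iota\kappa\varpi\approx\sigma\iota P\iota\kappa\varpi\approx\kappa\,\mathcal C_\sigma .
\]
In the last step, (i) is applied to a smooth function that equals $\kappa$ on the support of $\iota$. By \eqref{eq:Uflow}, the operator $Y=\mathcal C_\sigma U\mathcal C_\sigma^*$ satisfies $Y'\approx i(\kappa Y+Y\kappa)$. Proposition~\ref{prop:weak} applies to $d^{-C}Y$. Since $V$ is weak, the second term in \eqref{eq:five} is $O(d^{-\infty})\Sigma$.

\emph{Step 4: the mean terms.}
By (i) and (ii), $\mathcal C_\sigma\mathcal C_\sigma^*\approx P\iota^4|\sigma|^2$. The difference has operator norm at most $d^C$ and carries a momentum cutoff on the right. By \eqref{eq:two}, its pairing with $V$ is $O(d^{-\infty})\Sigma$. As in Step~2, we may then replace $\iota$ by $\one_{\{\kappa>0\}}$ at a cost $o(\Sigma)$. Now
\[
 (2\pi)^{-3}\int_{\kappa>0}\frac{\dd\eta}\kappa=\frac{T_+}{8\pi},\qquad \kappa+\frac{|\eta|^2}\kappa=\frac T\kappa .
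\]
Therefore
\[
 \frac1\pi\int\Tr(I_U^*\mathscr VI_U)\dd x=\frac1{16\pi^2}\int\Tr\bigl(V_0PT_++V_1PT_+^2\bigr)\dd z+o(\Sigma).
\]
Substitution in \eqref{eq:n1} completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\subsection{The frozen problem}

The function $t_+^2$ is convex, so the frozen count can be tested against plane waves, as in \cite{Kroger,Laptev}. Define
\[
 \Gamma=\zeta_QT_+\zeta_Q\ge0,\qquad \Gamma_0=S^{-1}\Gamma S^{-1}.
\]
Then $\Tr A_+^2\ge2\Tr(A\Gamma_0)-\Tr\Gamma_0^2$. By \eqref{eq:model},
\begin{align*}
 \Tr(A\Gamma_0)&=\Tr(B\Gamma)+\Tr(V_0\Gamma_0),\\
 \Tr(R_\delta\Gamma R_\delta\Gamma)&=\Tr\Gamma_0^2+2\Tr(V_1\Gamma_0^2)+\|\Gamma_0^{1/2}V_1\Gamma_0^{1/2}\|_2^2 .
\end{align*}
For $i=1,2$ we have $\|\Gamma_0^i-PT_+^i\|_{(2)}^2\le d^C\Sigma$. This follows from $\|\zeta_Q-P\|_{(1)}\lesssim\Sigma$, Lemma~\ref{lem:smooth}, the first relation in \eqref{eq:relations}, and the bound $\|[T_+,P]\|_2\le\|[T,P]\|_2$. The terms linear in $V_0$ and $V_1$ therefore cancel those of Proposition~\ref{prop:phase}, up to $O(d^{-\infty})\Sigma$. We obtain
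\begin{equation}\label{eq:frozen}
 32\pi^2\,n_1\ge\int\bigl(2\Tr(B\Gamma)-\Tr(R_\delta\Gamma R_\delta\Gamma)\bigr)\dd z-o(\Sigma).
\end{equation}

From now on $C$ and $c$ are absolute, and dependence on $\varepsilon$ and $\delta$ is shown.

\begin{proposition}\label{prop:surplus}
There is an absolute constant $c_1\in(0,1]$ such that
\[
 n_1\ge w\int\chi_1\bigl(1+c_1(1-\rho)\bigr)-\bigl(C\varepsilon+C_\varepsilon\delta+C_{\varepsilon,\delta}M^{-1/2}+o(1)\bigr)\Sigma .
\]
\end{proposition}

\begin{proof}
\emph{The linear term.}
Let $e_p$ be the plane wave on $\R^{d-4}$ with momentum $p$. Write $\varphi(\zeta e_p)=(\zeta-r_p)e_p$, so that
\[
 \hat r_p(K)=\bigl(1-\varphi(T(p+K''))\bigr)\hat\zeta(K).
\]
Since $\zeta=1$ on the support of $\theta$, we have $\int\Tr(B\Gamma)\dd z=\int T_+(p)\,b(p)\dd\nu$, where
\begin{align*}
 b(p)={}&\int\chi_1\Bigl(T(p)|1-r_p|^2-|\nabla''r_p|^2+2\im\bigl[(1-\bar r_p)\,p\cdot\nabla''r_p\bigr]\Bigr)\\
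 &-\int\chi\zeta_1\nabla''\zeta_1\cdot\nabla''|1-r_p|^2-\int g_0|1-r_p|^2 .
\end{align*}
Put
\[
 m_p^2=\int|\hat r_p(K)|^2\,\frac{1+|K''|^2+|p\cdot K''|^2}{\min\{1,|K''|^2\}}\dd K .
\]
By Plancherel's theorem, $|\int\chi_1r_p|$ and $|\int\chi_1\,p\cdot\nabla''r_p|$ are at most $\mathcal E(\chi_1)^{1/2}m_p$. By \eqref{eq:layer} and \eqref{eq:rot1}, $\int g_0\le(C\varepsilon+o(1))\cP$. Also $g_0\le C/\delta$. Estimating the other terms by Cauchy--Schwarz, we find for $T(p)>0$ that
\[
 b(p)\ge T(p)\int\chi_1-(C\varepsilon+o(1))\cP-C_{\varepsilon,\delta}\bigl(1+T(p)\bigr)\bigl(\cP^{1/2}m_p+m_p^2\bigr).
\]
Use \eqref{eq:jump} with $s=0$ and $k=16$, together with \eqref{eq:tail} and Cauchy--Schwarz in $p$. This gives
\begin{align*}
 \int T_+(1+T)\,m_p^2\dd\nu
 &\le Cw\int|\hat\zeta|^2\frac{1+|K''|^2}{\min\{1,|K''|^2\}}\min\Bigl\{1,\frac{|K''|+|K''|^2}M\Bigr\}^8\dd K\\
 &\le\frac{Cw}M\|\Delta\zeta\|_2^2 .
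\end{align*}
By \eqref{eq:zeta} and \eqref{eq:gain},
\begin{equation}\label{eq:linear}
 \int\Tr(B\Gamma)\dd z\ge32\pi^2w\int\chi_1-\bigl(C\varepsilon+C_{\varepsilon,\delta}M^{-1/2}+o(1)\bigr)\Sigma .
\end{equation}

\emph{The quadratic term.}
On $L^2(\R^{d-4})$ put $X=\delta\zeta^2+(1-\delta)\zeta\varphi\chi_1\varphi\zeta$. Then $0\le\zeta QR_\delta Q\zeta\le X\le1$. Hence
\[
 \Tr(R_\delta\Gamma R_\delta\Gamma)\le\Tr(T_+XT_+X)\le\Tr(T_+\chi_1T_+\chi_1)+2\|T_+(X-\chi_1)T_+\|_1 .
\]
With $\tilde\varphi=1-\varphi$, the identity $\zeta\chi_1=\chi_1$ gives
\[
 X-\chi_1=\delta(\zeta^2-\chi_1)+(1-\delta)\bigl(\zeta\tilde\varphi\chi_1\tilde\varphi\zeta-\zeta\tilde\varphi\chi_1-\chi_1\tilde\varphi\zeta\bigr).
\]
By \eqref{eq:jump} and \eqref{eq:zeta}, as above,
\[
 \|\one_{\{T\le-M\}}\zeta T_+\|_{(2)}^2\le C_\varepsilon M^{-1}\Sigma,\qquad
 \|\one_{\{T\le-M\}}\chi_1T_+\|_{(2)}^2\le C_\varepsilon\Sigma .
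\]
It follows that $\|T_+(X-\chi_1)T_+\|_{(1)}\le C_\varepsilon(\delta+M^{-1/2})\Sigma$.

The main term can be computed exactly. By \eqref{eq:gain} and \eqref{eq:rot2},
\begin{align*}
 \int\Tr(T_+\chi_1T_+\chi_1)\dd z
 &=\int|\hat\chi_1|^2\Bigl(32\pi^2w-\frac12\int|T_+(p)-T_+(p+K'')|^2\dd\nu\Bigr)\dd K\\
 &\le32\pi^2w\int\chi_1^2-cw\,\mathcal E(\chi_1)+o(\Sigma).
\end{align*}
Since $\chi_1\le\chi$, we also have
\[
 \int\chi_1(1-\rho)\le\int\chi_1\bigl(1-e^{\Delta/10}\chi_1\bigr)\le\int(\chi_1-\chi_1^2)+\mathcal E(\chi_1).
\]
Combining these estimates gives
\[
 \int\Tr(R_\delta\Gamma R_\delta\Gamma)\dd z\le32\pi^2w\int\chi_1\bigl(1-c_1(1-\rho)\bigr)+\bigl(C_\varepsilon(\delta+M^{-1/2})+o(1)\bigr)\Sigma .
\]
Insert this bound and \eqref{eq:linear} in \eqref{eq:frozen}.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{eq:layer}, the nonnegative function $\chi-\chi_1-\chi_2$ has integral at most $\varepsilon\cP$. Add Propositions~\ref{prop:thin} and~\ref{prop:surplus}, and use \eqref{eq:split}. Since $2\ge1+c_1(1-\rho)$ and $\int\chi(1-\rho)=\cP$, we get
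\[
 \mathcal M_\Omega(d)\ge w|\Omega|+\bigl(c_1-C\varepsilon-C_\varepsilon\delta-C_{\varepsilon,\delta}M^{-1/2}-o(1)\bigr)\Sigma .
\]
Choose $\varepsilon$, then $\delta$, then $M$, and finally $d_0$, so that each of the four errors is at most $c_1/8$ for $d\ge d_0$. None of these choices depends on $\Omega$. Thus
\[
 \mathcal M_\Omega(d)\ge w\bigl(|\Omega|+\tfrac12c_1\cP_\Omega(1/10)\bigr).
\]
The Fourier formula in \eqref{eq:perimeter} shows that $\cP_\Omega(1)\le10\,\cP_\Omega(1/10)$. Applying the result to the dilated set $\sqrt{\Lambda/d}\;\Omega$ gives \eqref{eq:main} with $c_0=c_1/20$.

At $\Lambda=W_k(\Omega)$, the right side of \eqref{eq:main} is larger than $k$. Hence at least $k+1$ of the values $\mu_j$, including $\mu_0$, lie strictly below $W_k(\Omega)$. This is \eqref{eq:polya}.
\end{proof}

\section{Positive corrections to the P\'olya bound}\label{sec:corr}

\subsection{A correction depending only on the volume}

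\begin{proof}[Proof of Corollary~\ref{cor:volume}]
Let $\Omega^*$ be the centred ball with the same volume as $\Omega$, and let $r$ be its radius. The Riesz rearrangement inequality \cite[Theorem~3.7]{LL} gives $\cP_\Omega(\tau)\ge\cP_{\Omega^*}(\tau)$.

Consider a point of $\Omega^*$ within $\sqrt{2\tau}$ of the boundary. A tangent half-space shows that the heat kernel centred there puts mass at least $\Phi(-1)$ outside the ball. Therefore
\[
 \frac{\cP_{\Omega^*}(\tau)}{|\Omega|}\ge\Phi(-1)\Bigl(1-\bigl(1-\sqrt{2\tau}/r\bigr)_+^d\Bigr)\ge c\min\{1,d\sqrt\tau/r\}.
\]
In terms of the Gamma function,
\[
 r\sqrt\Lambda=2\,\Gamma(1+d/2)^{2/d}\,\mathcal W^{1/d}\le d\,\mathcal W^{1/d}.
\]
Taking $\tau=d/\Lambda$ in \eqref{eq:main} proves \eqref{eq:cor1}.

After decreasing $c$, inequality \eqref{eq:cor2} follows from \eqref{eq:cor1} when $\mathcal W\ge1/2$. For smaller $\mathcal W$ it follows from $\mathcal M_\Omega(\Lambda)\ge1$. Finally, suppose that
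\[
 \frac k{1+c\min\{1,\sqrt d\,k^{-1/d}\}}<\mathcal W\le k .
\]
Then \eqref{eq:cor1} gives $\mathcal M_\Omega(\Lambda)>k$, so $\mu_k<\Lambda$. Letting $\mathcal W$ decrease to the left endpoint proves \eqref{eq:cor3}.
\end{proof}

\subsection{Sharpness}

For a ball, the two-term Weyl law \cite{Ivrii} reads
\[
 \mathcal M_\Omega(\Lambda)=\mathcal W+\frac14\,\frac{\omega_{d-1}|\partial\Omega|}{(2\pi)^{d-1}}\Lambda^{(d-1)/2}+o\bigl(\Lambda^{(d-1)/2}\bigr),\qquad\Lambda\to\infty .
\]
The second term equals $b_d\,\mathcal W^{1-1/d}$, and Stirling's formula gives $b_d\sim\frac e4\sqrt{2\pi d}$ as $d\to\infty$. Thus neither the exponent $-1/d$ nor the factor $\sqrt d$ in \eqref{eq:cor1} can be improved. The best constant $c$ is not determined here.

\begin{thebibliography}{99}
\small

\bibitem{Atkinson}
F.~V. Atkinson, \emph{Discrete and continuous boundary problems}, Academic Press, New York, 1964.

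\bibitem{BL}
D.~Bakry and M.~Ledoux, L\'evy--Gromov's isoperimetric inequality for an infinite dimensional diffusion generator, \emph{Invent. Math.} \textbf{123} (1996), 259--281.

\bibitem{BH}
D.~Bucur and A.~Henrot, Maximization of the second non-trivial Neumann eigenvalue, \emph{Acta Math.} \textbf{222} (2019), 337--361.

\bibitem{CKSTT}
J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka, and T.~Tao, Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$, \emph{Comm. Pure Appl. Math.} \textbf{57} (2004), 987--1014.

\bibitem{DS}
G.~Dai and Y.~Sun, P\'olya's conjecture for Neumann eigenvalues of annuli, preprint, 2026, arXiv:2610.05146.

\bibitem{Davies}
E.~B. Davies, \emph{Spectral theory and differential operators}, Cambridge University Press, Cambridge, 1995.

\bibitem{Filonov}
N.~Filonov, On the P\'olya conjecture for the Neumann problem in planar convex domains, \emph{Comm. Pure Appl. Math.} \textbf{78} (2025), 537--544.

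\bibitem{FLPS}
N.~Filonov, M.~Levitin, I.~Polterovich, and D.~A. Sher, P\'olya's conjecture for Euclidean balls, \emph{Invent. Math.} \textbf{234} (2023), 129--169.

\bibitem{FLPSn}
N.~Filonov, M.~Levitin, I.~Polterovich, and D.~A. Sher, P\'olya's conjecture for higher-dimensional Neumann balls, preprint, 2026, arXiv:2607.29305.

\bibitem{FL}
R.~L. Frank and S.~Larson, Semiclassical inequalities for Dirichlet and Neumann Laplacians on convex domains, \emph{Comm. Pure Appl. Math.} \textbf{79} (2026), 762--822.

\bibitem{HJLW}
X.~He, R.~Jiang, F.~Lin, and Z.~Wang, New qualitative and quantitative estimates for Neumann eigenvalues toward P\'olya's conjecture, preprint, 2026, arXiv:2610.19455.

\bibitem{HW}
X.~He and Z.~Wang, P\'olya's conjecture for thin products, \emph{Int. Math. Res. Not. IMRN} (2026), no.~16, rnag182.

\bibitem{Ivrii}
V.~Ya. Ivrii, Second term of the spectral asymptotic expansion of the Laplace--Beltrami operator on manifolds with boundary, \emph{Funct. Anal. Appl.} \textbf{14} (1980), 98--106.

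\bibitem{Kellner}
R.~Kellner, On a theorem of Polya, \emph{Amer. Math. Monthly} \textbf{73} (1966), 856--858.

\bibitem{Kroger}
P.~Kr\"oger, Upper bounds for the Neumann eigenvalues on a bounded domain in Euclidean space, \emph{J. Funct. Anal.} \textbf{106} (1992), 353--357.

\bibitem{Laptev}
A.~Laptev, Dirichlet and Neumann eigenvalue problems on domains in Euclidean spaces, \emph{J. Funct. Anal.} \textbf{151} (1997), 531--545.

\bibitem{LW}
A.~Laptev and T.~Weidl, Sharp Lieb--Thirring inequalities in high dimensions, \emph{Acta Math.} \textbf{184} (2000), 87--111.

\bibitem{LiBall}
Y.~Li, P\'olya's conjecture for the Neumann eigenvalues on Euclidean balls, preprint, 2026, arXiv:2607.25958.

\bibitem{LiShell}
Y.~Li, P\'olya's conjecture for Neumann eigenvalues of spherical shells, preprint, 2026, arXiv:2610.31464.

\bibitem{LL}
E.~H. Lieb and M.~Loss, \emph{Analysis}, 2nd ed., American Mathematical Society, Providence, RI, 2001.

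\bibitem{PV}
F.~Planchon and L.~Vega, Bilinear virial identities and applications, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} (4) \textbf{42} (2009), 261--290.

\bibitem{Polya1954}
G.~P\'olya, \emph{Mathematics and plausible reasoning}, Princeton University Press, Princeton, NJ, 1954.

\bibitem{Polya1961}
G.~P\'olya, On the eigenvalues of vibrating membranes, \emph{Proc. London Math. Soc.} (3) \textbf{11} (1961), 419--433.

\bibitem{Szego}
G.~Szeg\H{o}, Inequalities for certain eigenvalues of a membrane of given area, \emph{J. Rational Mech. Anal.} \textbf{3} (1954), 343--356.

\bibitem{TWD}
Q.~Tang and Z.~Wang, Strict Dirichlet P\'olya inequality for simply connected planar domains, preprint, 2026, arXiv:2610.13139.

\bibitem{TWN}
Q.~Tang and Z.~Wang, Strict Neumann P\'olya inequality for simply connected planar Lipschitz domains, preprint, 2026, arXiv:2612.14211.

\bibitem{TVV}
T.~Tao, A.~Vargas, and L.~Vega, A bilinear approach to the restriction and Kakeya conjectures, \emph{J. Amer. Math. Soc.} \textbf{11} (1998), 967--1000.

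\bibitem{Weinberger}
H.~F. Weinberger, An isoperimetric inequality for the $N$-dimensional free membrane problem, \emph{J. Rational Mech. Anal.} \textbf{5} (1956), 633--636.

\bibitem{Weyl}
H.~Weyl, \"Uber die asymptotische Verteilung der Eigenwerte, \emph{Nachr. Ges. Wiss. G\"ottingen, Math.-Phys. Kl.} (1911), 110--117.

\end{thebibliography}
\end{document}
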